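\documentclass[reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\usepackage[centering]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\title[Ancient Lagrangian Flows of Entropy Two]
{Liouville Rigidity for Ancient Lagrangian Mean Curvature Flows of Entropy Two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the non-static exact ancient solutions of Lagrangian mean curvature flow in $\C^n$ with bounded Lagrangian angle and entropy at most two. In every dimension, such a flow is the product of a Euclidean factor with a Joyce--Lee--Tsui translator or with the grim reaper. Equivalently, we determine all such flows whose blow-down consists of two planes with different Lagrangian angles. The planes may intersect in any dimension or coincide, and the flow is not assumed to be almost calibrated or to be a soliton. The proof uses a primitive of the Liouville form to separate the two sheets, a density estimate to obtain a rate of convergence, and a subharmonic function to identify the solution.
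\end{abstract}

\maketitle

\section{Introduction}

Let $F:M^n\times(-\infty,T)\to\C^n$ be an ancient solution of mean curvature flow, and write $L_t=F(M,t)$. Its entropy, in the sense of Colding and Minicozzi~\cite{CM}, is
\[
\Ent(F)=\sup_{x_0\in\C^n,\ \tau>0,\ t<T}\ (4\pi\tau)^{-n/2}\int_{L_t}e^{-|x-x_0|^2/4\tau}.
\]
Ancient solutions of small entropy are the models for the simplest singularities. For surfaces in $\R^3$, they were classified by Brendle and Choi~\cite{BC} and by Choi, Haslhofer, and Hershkovits~\cite{CHH}.

In the Lagrangian case, the work of Neves~\cite{Neves} shows that the blow-down of a flow with bounded Lagrangian angle is a union of special Lagrangian cones. The first non-static possibility is a pair of planes $P_1,P_2$ with different angles, which has entropy two. It is realized by the translators of Joyce, Lee, and Tsui~\cite{JLT}, which play an important part in Joyce's program~\cite{Joyce}.

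Two positions of the planes have been studied. Lambert, Lotay, and Schulze~\cite{LLS} showed that an exact almost calibrated flow is the union of the planes if they are transverse. Lotay, Schulze, and Sz\'ekelyhidi~\cite{LSS} showed that an exact flow is a translator if the planes meet along a line, assuming for $n\geq3$ that it is almost calibrated. The recent preprint~\cite{Tr} classifies exact embedded translators whose blow-down is a pair of planes meeting along a line. To our knowledge, the case $\dim(P_1\cap P_2)\geq2$ has remained open in general dimension, and with it the classification of non-static flows of entropy two. Related uniqueness theorems for self-expanders and for minimal submanifolds are found in \cite{LN,IJO,Lee,LW}.

Throughout the paper, $M$ is connected and has no boundary, $F$ is a smooth family of Lagrangian immersions with $\partial_tF=H$, and $F$ is proper on $M\times I$ for every compact interval $I$. The flow has \emph{bounded angle} if
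\[
F^*(dz_1\wedge\dots\wedge dz_n)=e^{i\theta}\,d\mathrm{vol}
\]
for a bounded smooth real function $\theta$. It is \emph{exact} if the Liouville form $\lambda=F^*\sum_j(x_j\,dy_j-y_j\,dx_j)$ is exact at each time. For $d\geq0$ and $\phi_1,\dots,\phi_d>0$ with $\sum_j\phi_j<\pi$, we denote by $\cT_\phi\subset\C^{d+1}$ the Joyce--Lee--Tsui translator recalled in \eqref{eq:JLT}. For $d=0$ it is the grim reaper. Our main result is the following.

\begin{theorem}\label{thm:main}
For every $n$ there is $\varepsilon>0$ with the following property. Let $F$ be an exact ancient Lagrangian mean curvature flow in $\C^n$ with bounded angle and $\Ent(F)<2+\varepsilon$. Then either $F$ is a static special Lagrangian immersion, or, up to a translation, a unitary transformation and a dilation, it is the translating flow of
\[
\cT_\phi\times\R^{n-d-1}
\]
for some $0\leq d\leq n-1$ and some $\phi$.
\end{theorem}

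The theorem makes no assertion about which special Lagrangians occur. Its non-static part is a consequence of the next statement, in which the position of the two planes is arbitrary.

\begin{theorem}\label{thm:planes}
Let $F$ be an exact ancient Lagrangian mean curvature flow in $\C^n$ with bounded angle and finite entropy. Suppose that one blow-down consists of two planes $P_1,P_2$, possibly equal, with angles $\theta_1>\theta_2$. Choose unitary coordinates in which
\begin{equation}\label{eq:normal}
P_1=\R^n,\qquad P_2=\operatorname{diag}(e^{i\phi_1},\dots,e^{i\phi_d},1,\dots,1)\R^n,\qquad 0<\phi_j<\pi .
\end{equation}
Then $d\leq n-1$,
\[
\phi_1+\dots+\phi_d+\theta_1-\theta_2=\pi,
\]
and $F$ is the translating flow of $\cT_\phi\times\R^{n-d-1}$, up to the equivalences in Theorem~\ref{thm:main}.
\end{theorem}

Taking $d=0$ characterizes the grim reaper cylinder in all dimensions.

\begin{corollary}\label{cor:reaper}
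Under the assumptions of Theorem~\ref{thm:planes}, if $P_1=P_2$, then $F$ is the product of a grim reaper with $\R^{n-1}$.
\end{corollary}

Theorem~\ref{thm:main} also applies to singularities. Recall that a Lagrangian is \emph{rational} if the periods of $\lambda$ form a discrete subgroup of $\R$.

\begin{corollary}\label{cor:blowup}
Consider a mean curvature flow of closed rational zero-Maslov Lagrangians in $\C^n$, and a singular point of Gaussian density less than $2+\varepsilon$. Every connected, smooth, proper ancient limit of blow-ups about points converging to the singular point is special Lagrangian or is one of the translators in Theorem~\ref{thm:main}.
\end{corollary}

The first step of the proofs resembles an argument of Gao, Ma, and Yao~\cite{GMY}. On an exact self-similar Lagrangian with Legendrian boundary, a primitive of $\lambda$ obeys a maximum principle and is constant on each boundary component. The differences of these constants govern rigidity, and a Lagrangian tangent to its position vector is flat. In our problem the two planes take the place of the boundary components. A primitive $\beta$ of $\lambda$ has the asymptotic value $-2t\theta_j$ on $P_j$, so the relative Liouville period is nonzero at every negative time. We show that $\beta$ takes no intermediate values. Hence the blow-down converges smoothly as a pair of sheets, even along $P_1\cap P_2$. The caloric function $\beta+2t\theta$ is due to Neves~\cite{Neves}, and it is used to separate sheets in \cite{LLS,LSS}; see also \cite{CQZ}. Our pointwise argument does not need the almost calibrated condition.

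The main new difficulty for $\dim(P_1\cap P_2)\geq2$ is that the two sheets could tilt away from each other at a rate slower than any power of the scale. We use the three-annulus method of \cite{CMc,LSS} and refine the double point argument of \cite{LSS}: at every large scale the sheets come within a bounded distance of each other. The entropy bound and a quantitative form of the cone rigidity in \cite{GMY} then give polynomial convergence. It follows that the flow is the product of a Euclidean factor with a translator whose planes meet along a line.

The remaining translator is of the kind studied in \cite{Tr}, and we do not claim its identification as a new statement. We give a direct proof under our hypotheses, based on a weighted version of Nance's calibrations~\cite{Nance} and on an explicit subharmonic function.

Section~\ref{sec:prelim} collects the Liouville identities, the structure of blow-downs, the model translators, and an algebraic inequality. In Section~\ref{sec:split} we separate the sheets and prove the splitting. In Section~\ref{sec:trans} we identify the translating factor and prove the results stated above.

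\section{Preliminaries}\label{sec:prelim}

Let $J$ be the complex structure and $\omega=\langle J\cdot,\cdot\rangle$, so that $\lambda=\langle JF,dF\rangle$. Write $\Box=\partial_t-\Delta$, and call $f$ \emph{caloric} if $\Box f=0$. We have $H=J\nabla\theta$, and $\theta$ and the coordinate functions are caloric. After a translation in time we assume $T>0$.

\begin{lemma}\label{lem:beta}
An exact flow carries a function $\beta$ with $d\beta=\lambda$ and $\Box\beta=-2\theta$. Moreover $|\nabla\beta|\leq|F|$, and $u=\beta+2t\theta$ satisfies
\[
\Box u=0,\qquad \nabla u=J(F^\perp-2tH).
\]
\end{lemma}

\begin{proof}
Cartan's formula gives $\partial_t\lambda=d(\langle JF,H\rangle-2\theta)$. Choose a primitive at one time and extend it by $\partial_t\beta=\langle JF,H\rangle-2\theta$. Then $\nabla\beta=JF^\perp$ and $\Delta\beta=\langle JF,H\rangle$, and the assertions follow.
\end{proof}

For $X=(x_0,t_0)$ and $t<t_0$, put
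\[
\rho_X=(4\pi(t_0-t))^{-n/2}e^{-|F-x_0|^2/4(t_0-t)},\qquad
S_X=H+\frac{(F-x_0)^\perp}{2(t_0-t)} .
\]
We omit the subscript when $X=(0,0)$. Finite entropy gives uniform bounds on area ratios. We use Huisken's monotonicity formula~\cite{Huisken} in its weighted form \cite{Ecker,LSS}. If $f\geq0$ has polynomial growth in $|F|$, locally uniformly in time, and $\Box f\leq h$ with $h\geq0$, then for $t_1<t_2<t_0$
\begin{equation}\label{eq:mono}
\int_{L_{t_2}}f\rho_X+\int_{t_1}^{t_2}\!\!\int_{L_t}f|S_X|^2\rho_X
\leq\int_{L_{t_1}}f\rho_X+\int_{t_1}^{t_2}\!\!\int_{L_t}h\rho_X .
\end{equation}
As $t_2\uparrow t_0<T$, the first term tends to the sum of the values of $f$ at the points lying over $X$.

We also use White's local regularity theorem~\cite{White}. Gaussian density ratios sufficiently close to one give interior curvature bounds. In particular, smooth proper flows whose area measures converge at each time to a static plane of multiplicity one converge smoothly.

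For $R_i\to\infty$, set $F^i(p,t)=R_i^{-1}F(p,R_i^2t)$, with images $L_t^i$. The following theorem was proved by Neves for blow-ups, and the same proof applies to blow-downs.

\begin{theorem}[{\cite[Theorem A]{Neves}, \cite[Theorem 3.1]{LLS}}]\label{thm:neves}
Suppose that $F$ has bounded angle and finite entropy. After passing to a subsequence, there are distinct numbers $\theta_1,\dots,\theta_N$ and nonzero integral special Lagrangian cones $C_1,\dots,C_N$ such that
\[
\int_{L^i_t}g(\theta)\,\varphi\longrightarrow\sum_jg(\theta_j)\int\varphi\,d\|C_j\|
\]
for all $t<0$, $g\in C^2(\R)$ and $\varphi\in C_c^\infty(\C^n)$.
\end{theorem}

We call this limit a \emph{blow-down} with angles $\theta_j$. By Allard's theorem~\cite{Allard}, there is $\varepsilon\in(0,1)$ such that every nonzero stationary integral $n$-dimensional cone in $\C^n$ of density less than $1+\varepsilon$ is a plane of multiplicity one. This is the constant in Theorem~\ref{thm:main}.

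\begin{lemma}\label{lem:dichotomy}
Under the assumptions of Theorem~\ref{thm:main} or Theorem~\ref{thm:planes}, either $\theta$ is constant, or the following holds: $\Ent(F)=2$, every blow-down consists of two planes with the same two angles $\theta_1>\theta_2$, and $\theta_2<\theta<\theta_1$. Under the assumptions of Theorem~\ref{thm:planes}, the second alternative holds.
\end{lemma}

\begin{proof}
Let $\Theta_j\geq1$ be the density of $C_j$. If $g\geq0$ is convex, then $\Box g(\theta)\leq0$. By \eqref{eq:mono}, $\int g(\theta)\rho_X$ increases to $\sum_j\Theta_jg(\theta_j)$ as $t\to-\infty$, for every $X$. Hence the pairs $(\theta_j,\Theta_j)$ do not depend on the blow-down, and $\Ent(F)=\sum_j\Theta_j$.

Taking $g$ to vanish exactly on $[\min\theta_j,\max\theta_j]$ shows that $\theta$ takes its values in this interval. If $N=1$, then $\theta$ is constant. Otherwise $N=2$ and $\Theta_j<1+\varepsilon$, so both cones are planes. The strict inequalities follow from the strong maximum principle.
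\end{proof}

We next recall the model translators from \cite{JLT}. For $a_1,\dots,a_d>0$ and $\xi\in\R$, define
\begin{gather*}
P(\xi)=\xi^{-2}\Big(e^{\xi^2}\prod_k(1+a_k\xi^2)-1\Big),\qquad
\psi_j(\xi)=\int_\xi^\infty\frac{d\tau}{(a_j^{-1}+\tau^2)\sqrt{P(\tau)}},\\
\gamma_j=(a_j^{-1}+\xi^2)^{1/2}e^{i\psi_j},\qquad
\alpha=\operatorname{arccot}\big(\xi\sqrt{P(\xi)}\big)\in(0,\pi),\qquad
\theta=\sum_j\psi_j-\alpha .
\end{gather*}
By \cite[Theorem D]{JLT}, whenever $\phi_j>0$ and $\sum_j\phi_j<\pi$, there is a unique choice of the $a_j$ with $\psi_j(-\infty)=\phi_j$.

Differentiation gives $d\theta/d\xi=P^{-1/2}$. We may therefore regard all these quantities as functions of $\theta\in(\sum_j\phi_j-\pi,0)$. With $b_j=|\gamma_j|^{-2}$, $B=1+\sum_jb_j$, and primes denoting $d/d\theta$, we have
\begin{equation}\label{eq:ode}
\bar\gamma_j\gamma_j'=\cot\alpha-i,\qquad \alpha'=-B,\qquad (\xi^2)'=2\cot\alpha,\qquad e^{\xi^2}\sin^2\alpha\leq1 .
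\end{equation}
Differentiating the first identity, we obtain
\begin{equation}\label{eq:K}
\gamma_j''=K_j\gamma_j,\qquad K_j=\frac{b_j(B-b_j)}{\sin^2\alpha}>0 .
\end{equation}
The translator is
\begin{equation}\label{eq:JLT}
\cT_\phi=\Big\{\big(x_1\gamma_1(\theta),\dots,x_d\gamma_d(\theta),\ \tfrac12(\xi(\theta)^2-|x|^2)-i\theta\big):
x\in\R^d,\ \textstyle\sum_j\phi_j-\pi<\theta<0\Big\}.
\end{equation}
It has Lagrangian angle $\theta$ and moves with unit speed along the last real axis.

The following inequality does not involve the flow. It will be used only in the last step of the proof.

\begin{lemma}\label{lem:alg}
Let $m\geq2$, $b_1,\dots,b_m>0$ and $B=\sum_jb_j$. If $E_1,\dots,E_{m-1},\nu$ are the rows of a unitary matrix of determinant $\pm1$, then
\[
\sum_{j=1}^m\frac{(\im\nu_j)^2}{B-b_j}\leq\sum_{j=1}^m\frac1{b_j}\sum_{k=1}^{m-1}(\im E_{kj})^2 .
\]
\end{lemma}

\begin{proof}
Let $E$ be the matrix with rows $E_k$, and let $v\in\R^m$. Then $\det(E,v)=\pm\sum_jv_j\bar\nu_j$. For $0\leq\tau\leq1$, the matrix $E^\tau=\re E+i\tau\im E$ is a convex combination of $E$ and $\bar E$, so its operator norm is at most one. Since $\det(E^0,v)$ is real,
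\[
\im\det(E,v)=\int_0^1\sum_{k,j}\im E_{kj}\,\re D_{kj}(\tau)\,d\tau .
\]
Here $D_{kj}(\tau)$ is the determinant $\det(E^\tau,v)$ with its $k$th row replaced by the coordinate vector $\epsilon_j$.

For fixed $j$, the numbers $\pm D_{kj}$ are the coefficients of a linear functional on $\Lambda^{m-2}\C^{m-1}$. This functional is the map induced by $E^\tau$, of norm at most one, followed by the wedge product with $\epsilon_j\wedge v$. Hence
\[
\sum_k|D_{kj}|^2\leq|\epsilon_j\wedge v|^2=|v|^2-v_j^2 .
\]
Since $\sum_jb_j(|v|^2-v_j^2)=\sum_j(B-b_j)v_j^2$, the Cauchy--Schwarz inequality gives
\[
\Big(\sum_jv_j\im\nu_j\Big)^2\leq\Big(\sum_{k,j}b_j^{-1}(\im E_{kj})^2\Big)\sum_j(B-b_j)v_j^2 .
\]
Take $v_j=\im\nu_j/(B-b_j)$.
\end{proof}

\section{Separation and splitting}\label{sec:split}

In this section $F$ satisfies the second alternative of Lemma~\ref{lem:dichotomy}.

\subsection{Separation by the Liouville primitive}

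\begin{proposition}\label{prop:sep}
Suppose that $F^i$ converges to a blow-down $P_1,P_2$. Over any compact subset of $\C^n\times(-\infty,0)$ and for large $i$, the flow $F^i$ consists of two sheets, disjoint in $M\times\R$. The $j$th sheet is a graph over $P_j$ converging smoothly to zero, and on it $\theta\to\theta_j$ smoothly.
\end{proposition}

\begin{proof}
Put $\beta^i(p,t)=R_i^{-2}\beta(p,R_i^2t)$ and fix $\kappa>0$. We first show that, for each $t<0$,
\begin{equation}\label{eq:measure}
\int_{L^i_t}\big(1-\cos\kappa(\beta^i+2t\theta)\big)\rho\longrightarrow0 .
\end{equation}
Let $\delta(\tau)=2-\int_{L_{-\tau}}\rho$. Then $\delta(\tau)\to0$ as $\tau\to\infty$, and $\delta(\tau)\geq\int_{-\infty}^{-\tau}\int|S|^2\rho$. Set $k=\kappa R_i^{-2}$. By Lemma~\ref{lem:beta}, on the time interval $[R_i^2t,-\tau]$ we have
\[
\Box(1+\cos ku)\leq k^2|\nabla u|^2\leq4\kappa^2t^2|S|^2 .
\]
By \eqref{eq:mono} and $\Ent(F)=2$, the integral in \eqref{eq:measure} is at most
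\[
4-\int_{L_{-\tau}}(1+\cos ku)\rho+4\kappa^2t^2\delta(\tau).
\]
As $i\to\infty$, this tends to $(2+4\kappa^2t^2)\delta(\tau)$ by dominated convergence. Letting $\tau\to\infty$ proves \eqref{eq:measure}.

Now fix $\Lambda>1$ and choose $\kappa$ with $2\kappa\Lambda(\theta_1-\theta_2)<\pi$. The two points $c_j(t)=e^{-2i\kappa t\theta_j}$ of the unit circle stay a definite distance apart for $t\in[-\Lambda,-\Lambda^{-1}]$. We claim that
\begin{equation}\label{eq:pointwise}
\min_j|e^{i\kappa\beta^i}-c_j(t)|\longrightarrow0
\quad\text{uniformly on }\{|F^i|\leq\Lambda,\ -\Lambda\leq t\leq-\Lambda^{-1}\}.
\end{equation}
Otherwise there are points $(p_i,t_i)$ in this set such that $t_i\to t$ and $e^{i\kappa\beta^i(p_i,t_i)}\to c\notin\{c_1(t),c_2(t)\}$. Choose a smooth function $\chi\geq0$ on the circle with $\chi(c)=1$ which vanishes near $c_1(t)$ and $c_2(t)$. By Lemma~\ref{lem:beta}, $f_i=\chi(e^{i\kappa\beta^i})$ satisfies
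\[
\Box f_i\leq C(1+|F^i|^2).
\]
Applying \eqref{eq:mono} with $X_i=(F^i(p_i,t_i),t_i)$, we obtain
\[
f_i(p_i,t_i)\leq\int_{L^i_{t-\tau}}f_i\rho_{X_i}+C(\tau+t_i-t).
\]
For small fixed $\tau>0$, the function $\chi$ also vanishes near both points $c_j(t-\tau)$. The integral then tends to zero, by \eqref{eq:measure} and Theorem~\ref{thm:neves}. This gives $1\leq C\tau$, which is false for small $\tau$.

By \eqref{eq:pointwise}, the part of the flow over $B_\Lambda\times[-\Lambda,-\Lambda^{-1}]$ is the disjoint union of two relatively open sets, according as $e^{i\kappa\beta^i}$ is close to $c_1(t)$ or to $c_2(t)$. Each set is a smooth proper flow in $B_\Lambda$. By \eqref{eq:measure} and Theorem~\ref{thm:neves}, the area measure of the $j$th set converges at each time to that of $P_j$, and on it $\theta\to\theta_j$ in measure. White's theorem completes the proof.
\end{proof}

Thus, for every sufficiently large $R$, the flow at scale $R$ consists of two nearly flat sheets, labelled by the approximate value of $\theta$. At this stage the approximating planes may depend on $R$.

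\subsection{Caloric functions of small growth}

All caloric functions below have polynomial growth in $|F|$, locally uniformly in time. For such a function, put
\[
I_f(R)=\Big(\int_{L_{-R^2}}f^2\rho\Big)^{1/2}.
\]
This is nondecreasing in $R$. The next lemma follows the method of \cite{CMc,LSS}, and its proof is short in view of Proposition~\ref{prop:sep}.

\begin{lemma}\label{lem:three}
Let $\mu\in(0,2)\setminus\{1\}$.
\begin{enumerate}
\item[(a)] There is $R_\mu$ such that, for every caloric $f$ and $R\geq R_\mu$,
\[
I_f(2R)>2^\mu I_f(R)\quad\Longrightarrow\quad I_f(4R)>2^\mu I_f(2R).
\]
\item[(b)] Let $f_i$ be caloric, with $I_{f_i}(R)=o(R^\mu)$ for each $i$. Suppose that $R_i\to\infty$ and $I_{f_i}(R_i)=1$. Along a subsequence, $f_i(\cdot,R_i^2t)$ converges for $t<0$ to a nonzero pair $g=(g_1,g_2)$ of affine functions on the planes of a blow-down. The convergence is locally smooth on each sheet, and Gaussian inner products converge. If $\mu<1$, then $g_1$ and $g_2$ are constant.
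\item[(c)] If $f$ is caloric and $I_f(R)=O(R^{\mu'})$ for some $\mu'<1$, then $f\in\operatorname{span}\{1,\theta\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose first only that $R_i\to\infty$ and $I_{f_i}(R_i)\leq1$, and rescale by $R_i$. For $X=(x,t)$ with $-1<t<0$, formula \eqref{eq:mono} and the Cauchy--Schwarz inequality give, at every point over $X$,
\[
f_i^2\leq\Big(\int_{L^i_{-1}}|f_i|\rho_X\Big)^2\leq\int_{L^i_{-1}}\frac{\rho_X^2}{\rho}
\leq C(t)\exp\frac{|x|^2}{2+2|t|}.
\]
Here $2+2|t|>4|t|$. By Proposition~\ref{prop:sep} and interior estimates, a subsequence therefore converges on $(-1,0)$, with convergence of Gaussian inner products, to a pair $g$ of solutions of the heat equation on $P_1$ and $P_2$. Expansion in Hermite polynomials gives
\[
I_g(r)^2=\sum_{m\geq0}c_mr^{2m}\quad(0<r<1),\qquad c_m\geq0,\qquad\sum_mc_m\leq1 ,
\]
where $c_m$ is the contribution of the caloric polynomials of parabolic degree $m$.

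If (a) fails, we obtain such a sequence with
\[
I_{f_i}(R_i)=1\leq2^\mu I_{f_i}(R_i/2),\qquad 2^\mu I_{f_i}(R_i/4)<I_{f_i}(R_i/2).
\]
In the limit, $\sum c_m4^{-m}\geq4^{-\mu}$ and
\[
\sum_mc_m4^{-m}\big(4^{m-\mu}+4^{\mu-m}-2\big)\leq0 .
\]
This is impossible because $\mu$ is not an integer.

In (b), part (a) and the growth assumption force $I_{f_i}(2R)\leq2^\mu I_{f_i}(R)$ for all $R\geq R_\mu$. A diagonal argument gives a limit for all $t<0$, with $I_g(1)=1$ and $I_g(r)\leq(2r)^\mu$ for $r\geq1$. Hence $c_m=0$ for $m>\mu$.

For (c), subtract from $f$ its orthogonal projection to $\operatorname{span}\{1,\theta\}$ in $L^2(L_{-R^2},\rho)$. Suppose that the remainder is nonzero for arbitrarily large $R$. By (b) with $\mu'<\mu<1$, we obtain a nonzero pair of constants orthogonal to $(1,1)$ and $(\theta_1,\theta_2)$, which is absurd. Thus $f=c+c'\theta$ at time $-R^2$ for all large $R$, and by \eqref{eq:mono} also at all later times. Since $\theta$ is not constant, $c$ and $c'$ do not depend on $R$.
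\end{proof}

Let $\mathcal A$ be the space of affine functions on $\C^n$. Let $\mathcal A_0$ be the subspace of those whose restriction to the flow lies in $\operatorname{span}\{1,\theta\}$. The elements of $\mathcal A_0$ are bounded on the flow.

\begin{lemma}\label{lem:near}
For every large $R\in2^{\mathbb N}$ there are points $p_R,q_R$ on the first and second sheets at time $-R^2$ such that
\[
|F(p_R)|=o(R),\qquad|F(p_R)-F(q_R)|\leq C .
\]
If all elements of $\mathcal A_0$ are constant on the flow, then $F(p_R)=F(q_R)$.
\end{lemma}

\begin{proof}
Choose a complement $V$ of $\mathcal A_0$ in $\mathcal A$. By Lemma~\ref{lem:three}(c), each $f\in V\setminus\{0\}$ satisfies
\begin{equation}\label{eq:lower}
I_f(2R)>2^{1/2}I_f(R)
\end{equation}
for some dyadic $R\geq R_{1/2}$. This condition is open in $f$, and by Lemma~\ref{lem:three}(a) it persists at larger dyadic scales. By compactness of the unit sphere of $V$, there is $R_*$ such that \eqref{eq:lower} holds for all $f\in V\setminus\{0\}$ and all dyadic $R\geq R_*$.

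Let $R_i\to\infty$ be dyadic, and choose a basis $f_i^1,\dots,f_i^N$ of $V$ orthonormal in $L^2(L_{-R_i^2},\rho)$. By Lemma~\ref{lem:three}(b) with $\mu=3/2$, a subsequence converges to orthonormal pairs $g^1,\dots,g^N$ of affine functions. By \eqref{eq:lower}, $I_{g^l}(2r)\geq2^{1/2}I_{g^l}(r)$ for all dyadic $r$. Letting $r\to0$ shows that the constant terms vanish. Hence
\[
G:P_1\times P_2\to\R^N,\qquad G(x,x')=\big(g_1^l(x)-g_2^l(x')\big)_{l=1}^N,
\]
is linear, and it is surjective because the $g^l$ are independent.

On the product of the two rescaled sheets at time $-1$, the maps $(p,q)\mapsto(f_i^l(p)-f_i^l(q))_l$ converge to $G$ in $C^1_{\mathrm{loc}}$. They therefore have zeros tending to $(0,0)$. At such a zero, $f(F(p))=f(F(q))$ for all $f\in V$. Since $\mathcal A=V\oplus\mathcal A_0$ and the sequence $R_i$ was arbitrary, both assertions follow.
\end{proof}

\subsection{Quantitative cone rigidity and splitting}

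\begin{proposition}\label{prop:rate}
The blow-down $P_1,P_2$ is unique. For large dyadic $R$, the $j$th sheet of $L_{-16R^2}\cap B_{4R}$ lies within distance $CR^{3/4}$ of $P_j$.
\end{proposition}

\begin{proof}
Let $X_R=(F(p_R),-R^2)$. At scale $R$ both sheets satisfy $|A|\leq C/R$, where $A$ is the second fundamental form. They thus move a bounded distance in a time interval of length $R$. By Lemma~\ref{lem:near}, at time $-R^2-R$ both pass within a bounded distance of $F(p_R)$.

Dilate this time slice about $F(p_R)$ by the factor $R^{-1/2}$. Each sheet then contains a graph over a ball $\{|y|\leq cR^{1/2}\}$ in a plane through the origin, of height at most $CR^{-1/2}(1+|y|^2)$. Such a graph has Gaussian area at least $1-C/R$. Since $\Ent(F)=2$, formula \eqref{eq:mono} yields
\begin{equation}\label{eq:deficit}
\int_{-\infty}^{-R^2-R}\!\!\int_{L_t}|S_{X_R}|^2\rho_{X_R}\leq\frac CR .
\end{equation}

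Now rescale by $R$. The centers $X_R$ and $X_{2R}$ become $(x_1,-1)$ and $(x_2,-4)$, with $x_1,x_2=o(1)$. By \eqref{eq:deficit} for both centers, the vector fields
\[
2(-1-t)H+(F-x_1)^\perp,\qquad 2(-4-t)H+(F-x_2)^\perp
\]
have $L^2$ norm $O(R^{-1/2})$ over $B_{10}\times[-100,-5]$. Eliminating $H$, we find that the same holds for
\[
(F-x_*(t))^\perp,\qquad x_*(t)=\tfrac13\big((4+t)x_1-(1+t)x_2\big)=o(1).
\]
All derivatives of the sheets are bounded. By interpolation, this field is $O(R^{-1/4})$ in $C^2$ over $B_6\times[-64,-8]$.

Write one sheet at a fixed time as the graph of $v(y)$ over a nearby linear plane, and write $x_*=(y_*,v_*)$. Then
\[
Z=v-v_*-(y-y_*)\cdot Dv
\]
is $O(R^{-1/4})$ in $C^2$. Along a ray from $y_*$, with arclength $r$, we have $\partial_r(rD^2v)=-D^2Z$. Hence $|A|$, and in particular $|H|$, is $O(R^{-1/4})$ over $B_5\times[-64,-8]$.

It follows that, over $B_4\times[-64,-8]$, each sheet lies within $CR^{-1/4}$ of a fixed affine plane. The regions corresponding to $R$ and $2R$ overlap. At the original scale, the directions of the two planes for these scales therefore differ by $O(R^{-1/4})$, and their points closest to the origin differ by $O(R^{3/4})$. Summation over dyadic scales proves the proposition.
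\end{proof}

\begin{proposition}\label{prop:split}
The integer $d$ in \eqref{eq:normal} is at most $n-1$. Up to the equivalences in Theorem~\ref{thm:main}, the flow is
\[
L_t=(L+te)\times\R^{n-d-1}.
\]
Here $L\subset\C^d\times\C$ is connected and properly immersed, $e=(0,1)$, and, writing the last coordinate as $s+iw$,
\[
\theta=-w,\qquad H=e^\perp,\qquad\theta_1=0 .
\]
\end{proposition}

\begin{proof}
Let $f$ be a linear function vanishing on $P_1$ and $P_2$. We claim that $I_f(R)=O(R^{3/4})$. Otherwise $I_f(4R_i)/R_i^{3/4}\to\infty$ along a dyadic sequence. By Lemma~\ref{lem:three}(b), the functions $f/I_f(4R_i)$ converge at scale $4R_i$ to a nonzero pair of affine functions. By Proposition~\ref{prop:rate}, this pair vanishes on the unit ball, a contradiction.

Lemma~\ref{lem:three}(c) now gives $f\in\mathcal A_0$. Conversely, the linear part of an element of $\mathcal A_0$ vanishes on both planes, since that element is bounded on the flow. Thus the orthogonal projection of $F$ to
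\[
(P_1+P_2)^\perp=J(P_1\cap P_2)
\]
has the form $v_0+\theta v$ for constant vectors $v_0,v$, and $\mathcal A_0$ is spanned by its components and the constants.

Suppose that $v=0$, as is automatic when $d=n$. By Lemma~\ref{lem:near}, $X_R$ is then a double point. Since the entropy is two, \eqref{eq:mono} gives $S_{X_R}\equiv0$ for $t<-R^2$. The flow is self-similar about $X_R$ for these times, so it agrees with a translate of its blow-down. Then $H=0$, and $\theta$ is constant because $M$ is connected. This contradicts $\theta_1\neq\theta_2$.

Hence $v\neq0$. Reverse the orientation and add a constant to $\theta$ if necessary, so that $\theta_1=0$. After an orthogonal change of the last $n-d$ coordinates, a dilation and a translation, we have
\[
\im z_{d+1}=-\theta,\qquad \im z_j=0\quad(j>d+1).
\]
By the Lagrangian condition, the real coordinate vectors with $j>d+1$ are everywhere tangent. By properness they split off a factor $\R^{n-d-1}$. Finally, $H=J\nabla\theta=-J\nabla w=e^\perp$, so the remaining factor translates.
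\end{proof}

\section{Rigidity of the translating factor}\label{sec:trans}

Let $L$ be the translator of Proposition~\ref{prop:split}. If $d=0$, it is a non-flat translating curve, hence the grim reaper. We therefore assume $d\geq1$. The flow $L+te$ is defined for all time and has entropy two. We now denote its blow-down planes in $\C^{d+1}$ by $P_1,P_2$; they meet in $\R e$. Put
\[
\ell=\theta_1-\theta_2>0,\qquad r=|x|,\qquad\sigma=r+s,\qquad\cL=\Delta+\langle e,\nabla\,\cdot\,\rangle ,
\]
where $x=(z,s+iw)$ is the position vector. The equation $H=e^\perp$ gives
\begin{equation}\label{eq:L}
\cL z_j=\cL\theta=0,\qquad\cL s=1,\qquad\cL e^{-s}=-|H|^2e^{-s}\leq0 .
\end{equation}

\subsection{Asymptotics}

\begin{lemma}\label{lem:asym}
After a translation in $\C^d$, there are disjoint open subsets $L_1,L_2$ of $L$ such that $\sigma$ is bounded on $L\setminus(L_1\cup L_2)$, and $L_j$ is the graph of a map
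\[
v_j:P_j\cap\{\sigma>\sigma_0\}\to P_j^\perp,\qquad |v_j|=o(r).
\]
With $r$ and $\sigma$ evaluated at the base point,
\begin{equation}\label{eq:decay}
|v_j+i\theta_je|+|Dv_j|+|\theta-\theta_j|\leq C(1+r)e^{-\sigma/2}\quad\text{on }L_j .
\end{equation}
Moreover, on all of $L$,
\begin{equation}\label{eq:harnack}
\min\{\theta_1-\theta,\ \theta-\theta_2\}\geq C^{-1}e^{-Cr}.
\end{equation}
\end{lemma}

\begin{proof}
A point $(z,s+iw)$ of $L$ corresponds to the point $(z,iw)$ of the flow at time $-s$. Put $R^2=|z|^2+|s|$. Since $w$ is bounded, a sequence of points satisfies $\sigma\to\infty$ if and only if $R\to\infty$ and $\limsup(-s/R^2)\leq0$.

Rescale the flow by $R$ along such a sequence, and let $(\hat z,\hat t)$ be a limit of $(z/R,-s/R^2)$. If $\hat t<0$, Proposition~\ref{prop:sep} gives smooth convergence near this point. If $\hat t=0$, then $|\hat z|=1$, so $\hat z\notin P_1\cap P_2$. In this case \eqref{eq:mono} and White's theorem give smooth convergence in a full parabolic neighborhood of $(\hat z,0)$.

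The resulting local graphs are unique once the approximate value of $\theta$ is specified, so they fit together to form $L_1$ and $L_2$. As $\sigma\to\infty$, we have $|v_j|=o(R)$, $\theta\to\theta_j$, and all derivatives of $v_j$ tend to zero. Also, $\sigma$ tends to infinity at points of $L_j$ if and only if it does so at their base points.

On $L$ we have $\cL\sigma\geq\sigma/r$ and $|\nabla\sigma|^2\leq2\sigma/r$. Hence $\cL e^{-\sigma/2}\leq0$. On $L_j\cap\{\sigma\geq\sigma_1\}$, with $\sigma_1$ large, consider the subsolution
\[
|\theta-\theta_j|-Ce^{-\sigma/2}-\eta(1+e^{-s}),\qquad\eta>0 .
\]
It is negative on the boundary if $C$ is large. It is also negative outside a compact set, since $\sigma\to\infty$ when $r\to\infty$ with $s$ bounded below. The maximum principle and the limit $\eta\to0$ give $|\theta-\theta_j|\leq Ce^{-\sigma/2}$. The value of $\sigma$ at a point of the graph is at least its value at the base point, so this also holds at the base point.

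After increasing $\sigma_0$, interior estimates on unit balls give the same bound for $H$ and $\nabla H$. The translator equation reads $(\partial_sv_j)^\perp=-H$. Therefore
\[
|\partial_sv_j|+|\partial_sDv_j|\leq Ce^{-\sigma/2}.
\]
Now $\sigma$ is nondecreasing in $s$ and $\sigma\geq2s$, so $\int_s^\infty e^{-\sigma/2}\,ds\leq C(1+r)e^{-\sigma/2}$. Thus $v_j$ converges as $s\to\infty$, and the limit is constant because $Dv_j\to0$. Its $w$-component is $-\theta_j$. The planes $P_j\cap\C^d$ are transverse, so one translation in $\C^d$ removes the other components of both limits. This changes $\sigma$ by a bounded amount, and \eqref{eq:decay} follows.

Let $h$ be either of the positive solutions $\theta_1-\theta$ and $\theta-\theta_2$. Every base point with $\sigma$ large can be joined to a fixed base point by a path of length $O(1+r)$ on which $\sigma$ stays large: first increase $s$, then move $z$ to $0$, and then move along the axis. Harnack's inequality gives $h\geq C^{-1}e^{-Cr}$ on $\{\sigma\geq\sigma_2\}$ for some $\sigma_2$.

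On $\{\sigma=\sigma_2\}$ we have $r=\sigma_2-s$, so $h\geq ce^{Cs}$ there for some $c>0$. By \eqref{eq:L}, $h-ce^{Cs}+\eta e^{-s}$ is a supersolution, and it tends to $+\infty$ at infinity in $\{\sigma\leq\sigma_2\}$. Hence $h\geq ce^{Cs}\geq ce^{-Cr}$ on this set as well.
\end{proof}

\subsection{The angle identity}

Since $\theta_2=-\ell$ is a Lagrangian angle of $P_2$, there is an integer $m\geq1$ with
\[
\phi_1+\dots+\phi_d+\ell=m\pi .
\]
We shall use the torus lemma \cite{Morgan}, \cite[Chapter 7]{Harvey}. It states that a form in $\Lambda^1\R^2\otimes\dots\otimes\Lambda^1\R^2$ attains its comass on a product of lines. As observed by Nance~\cite{Nance}, it follows that
\[
\re\Big[\bigwedge_j(dx_j+u_j\,dy_j)\Big]
\]
has comass at most one for any unit imaginary quaternions $u_j$. The same is true if a unit quaternion is inserted anywhere in the product.

\begin{proposition}\label{prop:angle}
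We have $m=1$.
\end{proposition}

\begin{proof}
Suppose that $m\geq2$. Call $\arccos\re q\in[0,\pi]$ the \emph{angle} of a unit quaternion $q$.

\medskip\noindent\textbf{Choice of quaternions.}
We first find unit imaginary quaternions $u_j$ such that
\[
q=(-1)^me^{\phi_1u_1}\cdots e^{\phi_du_d}
\]
has angle in $(0,\ell)$. If $\ell\geq\pi$, any $q\neq\pm1$ will do. Such a $q$ exists because varying $u_1$ produces infinitely many values.

Assume $\ell<\pi$. We use the following fact. If $a,b\in(0,\pi)$ and $a+b\geq\pi$, then the angles of the products $e^{au}e^{bu'}$ fill the nondegenerate interval $[|a-b|,2\pi-a-b]$.

Let $k$ be the first index for which $\Sigma=\phi_1+\dots+\phi_k$ exceeds $\pi-\ell$. Then $c=2\pi-\ell-\Sigma$ lies in $(0,\pi)$, and $k<d$ because $m\geq2$. Give all the factors with $j>k$ a common axis $u'$. Their product, multiplied by $(-1)^m$, is $e^{cu'}$.

If $\Sigma<\pi$, give the first $k$ factors a common axis, and apply the fact with $a=\Sigma$ and $b=c$. This produces an angle slightly less than $\ell$.

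If $\Sigma\geq\pi$, apply the fact with $a=\Sigma-\phi_k\in(0,\pi)$ and $b=\phi_k$. The product of the first $k$ factors can then be made to have angle slightly less than $2\pi-\Sigma=c+\ell$. Choosing $u'$ opposite to its axis again gives an angle slightly less than $\ell$.

In all cases, there are $\kappa\in(0,1)$ and a unit imaginary quaternion $u_0$ with $qe^{\kappa\ell u_0}=1$.

\medskip\noindent\textbf{A weighted calibration.}
Define
\[
\Xi=\frac{(-1)^d}{\kappa}\re\Big[\bigwedge_{j=1}^d(dx_j+u_j\,dy_j)\;e^{\kappa(s+u_0w)}\Big].
\]
By the torus lemma, $d\Xi$ has comass at most $e^{\kappa s}$. Let $\Pi_j=P_j-i\theta_je$, oriented by the angle $\theta_j$, and let $\Pi=\Pi_1+\Pi_2$. The orientation of $\Pi_2$ is $(-1)^m$ times that of the frame $(e^{i\phi_1}\epsilon_1,\dots,e^{i\phi_d}\epsilon_d,e)$, and $w=\ell$ on $\Pi_2$. Our choice of the $u_j$ therefore gives $d\Xi=e^{\kappa s}\,d\mathrm{vol}$ on both planes.

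Let $\eta_R=\eta(r/R)$, where $\eta\geq0$ is a cutoff equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Suppose that $\Psi$ is a function of a point and an oriented plane, supported in $\{R\leq r\leq2R\}$, which is $O(e^{\kappa s})$ together with its first derivatives. Then
\begin{equation}\label{eq:error}
\int_L\Psi-\int_\Pi\Psi\longrightarrow0\qquad\text{as }R\to\infty .
\end{equation}
Indeed,
\[
\kappa s-\sigma/2\leq-\min\{\kappa,1-\kappa\}\,r .
\]
By \eqref{eq:decay}, the graphical parts contribute an exponentially small difference. On the remaining parts $s\leq C-r$, so these contribute exponentially little as well.

Stokes' theorem and \eqref{eq:error}, applied to $d\eta_R\wedge\Xi$, give
\begin{equation}\label{eq:calib}
\int_L\eta_Re^{\kappa s}\geq\int_L\eta_R\,d\Xi=\int_\Pi\eta_Re^{\kappa s}+o(1).
\end{equation}
On the other hand, on both $L$ and $\Pi$ we have
\[
\operatorname{div}(e^{\kappa s}\nabla s)=e^{\kappa s}\big(\kappa+(1-\kappa)|H|^2\big).
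\]
Multiply by $\eta_R$, integrate by parts, and use \eqref{eq:error} again. We obtain
\[
\kappa\Big(\int_L\eta_Re^{\kappa s}-\int_\Pi\eta_Re^{\kappa s}\Big)=-(1-\kappa)\int_L\eta_Re^{\kappa s}|H|^2+o(1).
\]
Since $H\not\equiv0$, this contradicts \eqref{eq:calib}.
\end{proof}

\subsection{A subharmonic function and the classification}

By Proposition~\ref{prop:angle}, $\sum_j\phi_j<\pi$, and the interval $(\theta_2,\theta_1)$ is exactly the domain of the functions $\gamma_j$ associated with $\cT_\phi$. We may thus define on $L$
\[
Y_j=\im\big(\overline{\gamma_j(\theta)}\,z_j\big),\qquad\Phi=\sum_{j=1}^dY_j^2 .
\]

\begin{lemma}\label{lem:sub}
We have $\cL\Phi\geq0$.
\end{lemma}

\begin{proof}
At a given point, choose an orthonormal tangent frame $e_1,\dots,e_d,\nu$ with $\nabla\theta=|\nabla\theta|\nu$. This is automatic to arrange where $\nabla\theta\neq0$. Where $\nabla\theta=0$ we have $dw=0$, and any frame will do. Write $e_{kj}$ and $\nu_j$ for the complex components. By \eqref{eq:L} and \eqref{eq:K},
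\[
\cL Y_j=K_jY_j|\nabla\theta|^2+2|\nabla\theta|\im(\bar\gamma_j'\nu_j),\qquad e_k(Y_j)=\im(\bar\gamma_je_{kj}).
\]
Completing the square in $Y_j|\nabla\theta|$, we find
\[
\tfrac12\cL\Phi\geq\sum_{j,k=1}^d\big(\im(\bar\gamma_je_{kj})\big)^2-\sum_{j=1}^dK_j^{-1}\big(\im(\bar\gamma_j'\nu_j)\big)^2 .
\]

Set $\psi_{d+1}=0$ and $b_{d+1}=1$, so that $B=\sum_{j=1}^{d+1}b_j$. Put
\[
E_{kj}=e^{-i\psi_j}e_{kj},\qquad\tilde\nu_j=e^{i(\alpha-\psi_j)}\nu_j .
\]
The original frame is a unitary matrix of determinant $\pm e^{i\theta}$, and $\theta=\sum_j\psi_j-\alpha$. Hence $E_1,\dots,E_d,\tilde\nu$ form a unitary matrix of determinant $\pm1$. By \eqref{eq:ode} and \eqref{eq:K}, the last inequality becomes
\[
\tfrac12\cL\Phi\geq\sum_{j,k=1}^d\frac{(\im E_{kj})^2}{b_j}-\sum_{j=1}^d\frac{(\im\tilde\nu_j)^2}{B-b_j}.
\]
Finally, $\im E_{k,d+1}=dw(e_k)=-d\theta(e_k)=0$. The right-hand side is therefore nonnegative by Lemma~\ref{lem:alg}.
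\end{proof}

\begin{proposition}\label{prop:JLT}
The immersion $L$ is a diffeomorphism onto a translate of $\cT_\phi$.
\end{proposition}

\begin{proof}
Since $\alpha'\leq-1$, we have $\sin\alpha\geq\frac2\pi\min\{\theta_1-\theta,\theta-\theta_2\}$. By \eqref{eq:ode} and \eqref{eq:harnack}, $|\gamma_j(\theta)|^2\leq C(1+r)$. Thus $\Phi$ has polynomial growth.

The derivatives $\psi_j'=-b_j$ are bounded, and $\psi_j$ tends to $0$ at $\theta_1$ and to $\phi_j$ at $\theta_2$. By \eqref{eq:decay}, $\Phi$ is bounded on $L_1\cup L_2$ by a polynomial in $r$ times $e^{-\sigma}$. In particular, $\Phi\to0$ as $r\to\infty$ with $s$ bounded below.

As in Lemma~\ref{lem:asym}, we apply the maximum principle to the subsolution $\Phi-\eta(1+e^{-s})$. It is negative outside a compact set, because $r\leq C-s$ off $L_1\cup L_2$, while on $L_1\cup L_2$ the function $\Phi$ is bounded by a polynomial in $|s|$. Letting $\eta\to0$ gives $\Phi\equiv0$. Therefore
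\[
z_j=x_j\gamma_j(\theta)
\]
for smooth real functions $x_1,\dots,x_d$ on $L$.

Translators are real analytic, so $d\theta\neq0$ on a dense open set. By \eqref{eq:ode}, the Lagrangian condition reads
\[
d\Big(s+\tfrac12\sum_jx_j^2\Big)\wedge d\theta=0 .
\]
Locally on this set, $s=h(\theta)-\frac12\sum_jx_j^2$ for some function $h$, and $(x_1,\dots,x_d,\theta)$ are coordinates. The determinant of the coordinate frame is
\[
\gamma_1\cdots\gamma_d\Big(h'-i+(\cot\alpha-i)\sum_jb_jx_j^2\Big),
\]
and it must be a real multiple of $e^{i\theta}$. Since $\gamma_1\cdots\gamma_d$ has argument $\theta+\alpha$, this forces $h'=\cot\alpha=\frac12(\xi^2)'$.

Thus $s+\frac12\sum_jx_j^2-\frac12\xi(\theta)^2$ is constant on $L$. After a translation along $e$, the immersion takes its values in $\cT_\phi$. It is a proper local diffeomorphism to this simply connected manifold, and $L$ is connected. Hence it is a diffeomorphism.
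\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:planes} and Corollary~\ref{cor:reaper}}]
By Lemma~\ref{lem:dichotomy}, the results of Section~\ref{sec:split} apply. Proposition~\ref{prop:split} gives $d\leq n-1$ and the splitting. If $d=0$, the translating factor is the grim reaper, whose angle varies over an interval of length $\pi$. If $d\geq1$, Propositions~\ref{prop:angle} and~\ref{prop:JLT} give the angle identity and identify the factor.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:main}}]
By Lemma~\ref{lem:dichotomy}, either $\theta$ is constant, so that $H=0$, or the hypotheses of Theorem~\ref{thm:planes} hold.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary~\ref{cor:blowup}}]
The angle of the original flow is bounded by the maximum principle, and this bound passes to the limit. By \eqref{eq:mono}, the entropy of the limit is at most the Gaussian density of the singular point.

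The proof of Lemma~\ref{lem:beta} shows that $\partial_t\lambda$ is exact, so the periods of $\lambda$ lie in a fixed discrete group. After magnification by a factor $R$, every nonzero period has absolute value at least $cR^2$. The period along any loop in the limit is finite, and must therefore vanish. The limit is exact, and Theorem~\ref{thm:main} applies.
\end{proof}

\end{document}
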